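# A sharp Koopman–Takens theorem and a rank one system with simple Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koltai and Kunde showed that, for a dense set of measure-preserving transformations, the linear least squares filter predicts a prevalent observable exactly in the limit of infinite delay. We determine all transformations for which predictive observables are prevalent: they are those with simple spectrum and no Lebesgue component. This class is generic, and it contains every ergodic system with discrete spectrum, as Koltai and Kunde conjectured. They also asked whether it contains every rank one system. We show that it does not, by constructing a rank one transformation of a probability space with simple Lebesgue spectrum.

## 1 Introduction

Let $T$ be an invertible measure-preserving transformation (mpt) of a probability space $(\mathbb X,\mu)$, observed through a function $f\in L^2_\mu$. The least squares filter, or Wiener filter, estimates $f(Tx)$ by a linear combination of $f(x),f(T^{-1}x),\dots,f(T^{-d+1}x)$. One calls $f$ *weakly predictive* if the mean square error tends to zero as $d\to\infty$. One calls it *predictive* if every function in $L^2_\mu$ can be approximated by such combinations.

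Takens' theorem [Tak81] guarantees nonlinear reconstruction from delays for generic systems and observables. Sauer, Yorke and Casdagli [SYC91] obtained a version for *prevalent* observables, a substitute for "almost every" in infinite dimensions. Koltai and Kunde [KK24] found a linear counterpart, consisting of three statements:

- For a dense set of $T$, predictive observables are prevalent and generic.
- For generic $T$, predictive observables are generic.
- For a dense set of $T$, all observables are weakly predictive.

They conjectured that prevalence holds for all ergodic $T$ with discrete spectrum [KK24, section 3.3]. They asked whether it holds for all $T$ of rank one [KK24, section 3.5].

We settle both problems. Let $\mathrm{MPT}$ be the space of invertible mpts with the weak topology. We say that $T$ has a *Lebesgue component* if Lebesgue measure on the whole circle is absolutely continuous with respect to the maximal spectral type of $T$.

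**Sharp Koopman–Takens theorem.** *Let $(\mathbb X,\mu)$ be a nonatomic standard probability space.*

*(a) Theorem 7: Predictive observables are prevalent in $L^2_\mu$ if and only if $T$ has simple spectrum and no Lebesgue component. For every other $T$, the nonpredictive observables are prevalent.*

*(b) Theorem 8: For generic $T\in\mathrm{MPT}$, and for every ergodic $T$ with discrete spectrum, all observables are weakly predictive and the predictive ones are prevalent and generic.*

*(c) Theorem 16 and Corollary 17: There is a rank one $T\in\mathrm{MPT}$ with simple Lebesgue spectrum. For this $T$, and for a dense set of others, a prevalent observable is not even weakly predictive.*

Part (b) strengthens each of the three statements of [KK24]. It also holds for real, bounded or smooth observables, and for generic measure-preserving homeomorphisms. Theorem 9 extends (a) to any finite number of observables. In particular, two observables suffice for every rank one system.

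Parts (a) and (b) use classical tools, and most of the work goes into (c). That part relates to earlier results as follows.

(i) The spectral type of a rank one system is a generalized Riesz product [Bou93, CN94]. It is singular for almost all of Ornstein's examples [Bou93], and whenever the cutting numbers satisfy $\sum q_n^{-2}=\infty$ [KR97]. Whether it is always singular is a long-standing question. To our knowledge, Theorem 16 gives the first counterexample on a probability space. For rank one flows see Prikhod'ko [Pri10]. A preprint of el Abdalaoui [eA22] presents $L^1$-flat polynomials with coefficients $0,1$ and an example with infinite invariant measure.

(ii) A recent manuscript of OpenAI [OAI26a] constructs a volume-preserving diffeomorphism of the three-torus with simple Lebesgue spectrum, solving Banach's problem. Its main theorem does not assert the rank one property, which is the point at issue here. Our construction is different.

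(iii) Spectral problems of this kind are tied to flat polynomials [Bou93, Gue99]. Flat polynomials with coefficients $\pm1$ and asymptotically optimal constants were obtained in [OAI26b, OAI26c]. We borrow several ideas from that work: an auxiliary torus with pairwise nonparallel frequencies, quadratic phases on blocks whose spectra are packed into the circle, and vectors orthogonal to exactly one frequency. The rank one problem requires more than one flat sign sequence. We need integers $a_k$ such that the sequence $(z^{a_k})_k$ is flat for *all* unimodular $z$ away from $1$ at once.

No theorem from the works in (i)–(iii) is used in our proofs.

Section 2 fixes notation, and section 3 proves (a) and (b). Section 4 constructs the flat polynomials, from which section 5 builds the rank one system. Section 6 lists remaining questions.

## 2 The least squares filter and the spectrum

### 2.1 Preliminaries

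Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=\exp(2\pi i t)$. Let $m$ be Lebesgue measure on $\mathbb T$, and $\|\cdot\|_2$ the norm of $L^2(m)$. The Koopman operator is $\mathcal Uf=f\circ T$. The weak topology on $\mathrm{MPT}$ is the strong operator topology on Koopman operators. A set is *generic* if it contains a dense $G_\delta$ set.

For $f\in L^2_\mu$ put
$$\mathcal K_f=\overline{\operatorname{span}}\{\mathcal U^{-j}f: j\ge0\},\qquad \mathcal Z_f=\overline{\operatorname{span}}\{\mathcal U^{j}f: j\in\mathbb Z\}.$$
The filter of depth $d$ projects $\mathcal Uf$ orthogonally onto the span of $f,\dots,\mathcal U^{-d+1}f$. Its error therefore decreases to $\operatorname{err}(f):=\operatorname{dist}(\mathcal Uf,\mathcal K_f)$.

**Definition 1 (Predictiveness [KK24]).** The observable $f$ is *weakly predictive* if $\operatorname{err}(f)=0$, and *predictive* if $\mathcal K_f=L^2_\mu$.

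**Definition 2 (Prevalence [SYC91]).** A Borel subset of a Banach space $V$ is *prevalent* if there is a finite-dimensional *probe space* $E\subset V$ such that, for every $v\in V$, the set contains Lebesgue-almost every point of $v+E$. Its complement is then called *shy*.

By Fubini's theorem a probe space may be enlarged. Hence real and complex probes give the same notion in a complex space, and no set is both prevalent and shy.

We use the spectral theorem in the following form (see [Nad20]). There are a finite measure $\sigma_T$ on $\mathbb T$, the *maximal spectral type*, and a multiplicity function $M:\mathbb T\to\{1,2,\dots,\infty\}$. They identify $L^2_\mu$ with the space of $\sigma_T$-square-integrable fields $f(t)\in\mathbb C^{M(t)}$, where $\mathbb C^\infty$ means $\ell^2$. The operator $\mathcal U$ becomes multiplication by $e(t)$.

The *spectral measure* $\sigma_f=|f(t)|^2\sigma_T$ satisfies $\langle\mathcal U^jf,f\rangle=\int e(jt)\,d\sigma_f$. Every finite measure absolutely continuous with respect to $\sigma_T$ is a spectral measure. Moreover $\mathcal Z_f\cong L^2(\sigma_f)$, with $f$ corresponding to the constant $1$.

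The number $\operatorname{mult}(T)=\operatorname{ess\,sup}M$ is the least number of vectors whose two-sided orbits span a dense subspace. The spectrum is *simple* if $\operatorname{mult}(T)=1$. We say that $T$ has *simple Lebesgue spectrum* if the restriction of $\mathcal U$ to the functions of mean zero is unitarily equivalent to multiplication by $e(t)$ on $L^2(m)$.

### 2.2 The prediction error

**Theorem 3 (Szegő–Kolmogorov; see [Sim10, chapter 2]).** *If $w_f$ is the density of the absolutely continuous part of $\sigma_f$, then $\operatorname{err}(f)^2=\exp\int\log w_f\,dm$.*

**Lemma 4.** *An observable $f$ is predictive if and only if it is weakly predictive and $\mathcal Z_f=L^2_\mu$. The predictive and the weakly predictive observables each form a $G_\delta$ set.*

*Proof.* If $\mathcal Uf\in\mathcal K_f$, then $\mathcal U\mathcal K_f\subset\mathcal K_f$, so $\mathcal K_f=\mathcal Z_f$. This gives the first claim. The functions $\operatorname{err}(f)$ and $\operatorname{dist}(g,\mathcal K_f)$ are infima, over polynomials, of continuous functions of $f$. Their zero sets are thus $G_\delta$. Now let $g$ run through a countable dense set. ∎

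## 3 Prevalence of predictive observables

### 3.1 All or almost no observables are weakly predictive

**Proposition 5.** *If $T$ has no Lebesgue component, every observable is weakly predictive. Otherwise the weakly predictive observables form a shy dense $G_\delta$ set in $L^2_\mu$.*

*Proof.* In the first case there is a set $A$ with $m(A)>0=\sigma_T(A)$. Every $w_f$ vanishes almost everywhere on $A$, and Theorem 3 applies.

In the second case choose $p$ with $\sigma_p=m$. Given $f$, let $u\in L^2(m)$ represent its orthogonal projection to $\mathcal Z_p$. Since $\mathcal Z_p$ reduces $\mathcal U$, we have $w_{f+\lambda p}\ge|u+\lambda|^2$. With $\log^-=\max(-\log,0)$,
$$\int_{\mathbb R}\log^-|c+\lambda|\,d\lambda\le2\qquad\text{for every }c\in\mathbb C.\tag{1}$$
By Fubini's theorem, $\int\log w_{f+\lambda p}\,dm>-\infty$ for almost every real $\lambda$. This proves shyness.

For density, multiply $f$ in the spectral model by the indicator of $\mathbb T\setminus(0,1/n)$. The resulting observables are weakly predictive by Theorem 3, and they converge to $f$. ∎

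### 3.2 The spectrum decides prevalence

An *observable space* is a real Banach space $V$, continuously embedded in $L^2_\mu$, whose complex linear span is dense. Examples are the real and complex spaces $L^2_\mu$ and $L^\infty_\mu$. Another is $C^k(\mathbb M,\mathbb R)$ for a compact smooth manifold $\mathbb M$ and a measure of full support.

**Lemma 6.** *If $T$ has simple spectrum and $V$ is an observable space, then $\{f\in V:\mathcal Z_f=L^2_\mu\}$ is a prevalent dense $G_\delta$ set in $V$.*

*Proof.* Identify $L^2_\mu$ with $L^2(\sigma)$, where $\sigma=\sigma_T$, and put $N_f=\{t:f(t)=0\}$. Then $\mathcal Z_f=L^2_\mu$ if and only if $\sigma(N_f)=0$. For fixed $f,p$, the sets $N_{f+\lambda p}\setminus(N_f\cap N_p)$ are disjoint for different $\lambda$. Hence
$$N_{f+\lambda p}=N_f\cap N_p\pmod\sigma\qquad\text{for all but countably many }\lambda.\tag{2}$$

The set $O_n=\{f\in V:\sigma(N_f)<1/n\}$ is open, because for every $c>0$
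$$\sigma(N_{f'})\le\sigma\{|f|\le c\}+c^{-2}\|f-f'\|_{L^2_\mu}^2 .$$
Choose $v_1,v_2,\ldots\in V$ with dense span in $L^2_\mu$. Then $\sigma(N_{v_1}\cap\dots\cap N_{v_J})<1/n$ for some $J$. By repeated use of (2), any $f\in V$ satisfies $f+\sum_{j\le J}\lambda_jv_j\in O_n$ for suitable arbitrarily small real $\lambda_j$. So $O_n$ is dense.

By Baire's theorem, $\bigcap_nO_n$ is a dense $G_\delta$ set. By (2), any of its elements spans a probe space. ∎

**Theorem 7.** *Let $T\in\mathrm{MPT}$.*

1. *If the spectrum is not simple, no observable is predictive.*
2. *If it is simple without a Lebesgue component, the predictive observables form a prevalent dense $G_\delta$ set in every observable space.*
3. *If it is simple with a Lebesgue component, they form a shy dense $G_\delta$ set in $L^2_\mu$.*

*Proof.* Part 1 follows from $\mathcal K_f\subset\mathcal Z_f$. By Lemma 4, the predictive observables are the intersection of the sets in Proposition 5 and Lemma 6. This gives parts 2 and 3. ∎

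The mere existence of a one-sided cyclic vector for simple spectrum goes back to Bram [Bra55].

### 3.3 A generic mpt has a prevalent set of predictive observables

We quote three results.

- The conjugates of an aperiodic mpt are dense in $\mathrm{MPT}$ (the Conjugacy Lemma [Hal17, p. 77]).
- The mpts with simple spectrum form a dense $G_\delta$ set ([Nad20, Theorem 8.26]; see also [KS67]).
- Let $\mathbb M$ be a compact connected manifold of dimension at least two. Let $\mu$ be nonatomic, positive on nonempty open sets and zero on the boundary. Then every conjugation-invariant dense $G_\delta$ subset of $\mathrm{MPT}$ meets the space of $\mu$-preserving homeomorphisms in a dense $G_\delta$ set for the uniform topology [AP00, Corollary 10.4].

**Theorem 8.** *For generic $T\in\mathrm{MPT}$, every $f\in L^2_\mu$ is weakly predictive, and the predictive observables form a prevalent dense $G_\delta$ set in every observable space. The same holds for every ergodic $T$ with discrete spectrum, and for a generic $\mu$-preserving homeomorphism of a manifold as above.*

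*Proof.* By Proposition 5 and Theorem 7, we need simple spectrum and no Lebesgue component. An ergodic system with discrete spectrum has simple eigenvalues and atomic $\sigma_T$, so it qualifies.

For the generic statements we use the well-known genericity of rigidity. Let $(g_i)$ be dense in $L^2_\mu$. The $G_\delta$ set
$$\bigcap_{l\ge1}\bigcup_{n\ge l}\{T:\|\mathcal U_T^ng_i-g_i\|_{L^2_\mu}<1/l\text{ for }i\le l\}$$
consists of the $T$ with $\mathcal U_T^{n_j}\to\mathrm{id}$ strongly along some sequence $n_j\to\infty$. It is conjugation invariant and contains a copy of an irrational rotation, so it is dense.

Such a $T$ has no Lebesgue component, since $\sigma_p=m$ would give $\langle\mathcal U^np,p\rangle=0$ for all $n\ge1$. Intersect this set with the set of mpts with simple spectrum. For homeomorphisms, apply the third quoted result. ∎

### 3.4 Several observables

Call $(f_1,\dots,f_r)$ *jointly predictive* if $\mathcal K:=\overline{\mathcal K_{f_1}+\dots+\mathcal K_{f_r}}$ equals $L^2_\mu$. As in Lemma 4, this is a $G_\delta$ condition, and so is the condition $\mathcal U\mathcal K=\mathcal K$.

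If $T$ has no Lebesgue component, put $\ell(T)=0$. Otherwise we normalize $\sigma_T=m+\sigma_s$ with $\sigma_s$ singular, and let $\ell(T)$ be the essential infimum of $M$ with respect to $m$. In both cases $\ell(T)\le\operatorname{mult}(T)$.

**Theorem 9.** *Jointly predictive $r$-tuples are prevalent in $(L^2_\mu)^r$ if $r\ge\max\{\operatorname{mult}(T),\ell(T)+1\}$. Otherwise they are shy.*

*Proof.* If $r<\operatorname{mult}(T)$ there are none. So let $r\ge\operatorname{mult}(T)$ and write $\ell=\ell(T)$. Represent a tuple by the $M(t)\times r$ matrix $F(t)$ with columns $f_i(t)$.

**1. The case $\ell=r$.** We use the determinant argument of multivariate prediction theory [WM57]. Here $F(t)$ is square for $m$-almost every $t$. Suppose the tuple is jointly predictive. Then $f_i\in\mathcal U^{-1}\mathcal K$ for all $i$. So for each $\varepsilon>0$ there is a matrix polynomial $Q$ with $Q(0)=I$ and $\int\|F(t)Q(e(-t))\|^2dm<\varepsilon$. Jensen's formula and Jensen's inequality give
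$$\int\log|\det F|\,dm\le\int\log|\det (F(t)Q(e(-t)))|\,dm\le\tfrac r2\log\varepsilon .$$
Thus $\int\log|\det F|\,dm=-\infty$.

For arbitrary $F$, apply (1) to the eigenvalues of $F(t)$. This shows that $\int\log|\det(F+\lambda I)|\,dm>-\infty$ for almost every real $\lambda$, which proves shyness.

**2. The case $\ell<r$: the probe.** If $\ell>0$, choose disjoint sets $B_1,\dots,B_r\subset\{M=\ell\}$ with $m(B_j)>0=\sigma_s(B_j)$, and let $B_0$ be the rest of $\mathbb T$. If $\ell=0$, use only $B_0=\mathbb T$.

On $B_j$, add to $F(t)$ the first $M(t)$ rows of a constant $r\times r$ matrix $\Lambda_j$. These perturbations form a finite-dimensional space. Denote the perturbed tuple by $F_\Lambda$.

By Fubini's theorem, for almost every $\Lambda$ the matrix $F_\Lambda(t)$ has rank $M(t)$ almost everywhere. The two-sided orbits of its columns then span a dense subspace. It remains to show that $\mathcal U\mathcal K=\mathcal K$ for almost every $\Lambda$. For $\ell=0$ this follows from Proposition 5.

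**3. The case $0<\ell<r$: invariance.** If $\mathcal U\mathcal K\neq\mathcal K$, take a unit vector $g\in\mathcal K\ominus\mathcal U^{-1}\mathcal K$. Its orbit is orthonormal, so $\sigma_g=m$. Since $g\perp\mathcal U^{-1}\mathcal K$, the entries of $\varphi(t)=F_\Lambda(t)^*g(t)$ have no negative Fourier coefficients. They therefore lie in the Hardy space $H^2$. They do not all vanish, because $g\in\mathcal K$.

Let $\mathcal N$ be the field of quotients of $H^\infty$ functions. It contains $H^2$, and its nonzero elements are nonzero almost everywhere [Dur70, chapter 2]. Put
$$V_j=\{\varphi\in\mathcal N^r:\varphi(t)\in\operatorname{ran}F_\Lambda(t)^*\text{ for a.e. }t\in B_1\cup\dots\cup B_j\}.$$
These are decreasing vector spaces over $\mathcal N$, and $V_j$ depends only on $\Lambda_1,\dots,\Lambda_j$. It suffices to show that $V_r=0$.

Fix $\Lambda_1,\dots,\Lambda_{j-1}$, and suppose $0\ne\varphi\in V_{j-1}$. As $\ell<r$, a given nonzero vector lies outside the range of almost every $r\times\ell$ matrix. By Fubini's theorem, $\varphi\notin V_j$ for almost every $\Lambda_j$. So the dimension drops at each step until it is zero. Since $\dim V_0=r$, we get $V_r=0$ for almost every successive choice of $\Lambda_1,\dots,\Lambda_r$. The condition $\mathcal U\mathcal K=\mathcal K$ is Borel, so it holds for almost every $\Lambda$. ∎

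## 4 Flat polynomials

For real functions $u,v$ on $\mathbb T$ we write $u\le_\varepsilon v$ if $\|(u-v)_+\|_2\le\varepsilon$. When such inequalities are added or chained, the errors add.

### 4.1 Preliminaries

**Lemma 10.** *If the frequencies of a trigonometric polynomial $Q$ lie among $N$ consecutive integers, then $\|Q(t)G(Nt)\|_2=\|Q\|_2\|G\|_2$ for all $G\in L^2(m)$.*

*Proof.* The frequencies of $|Q|^2$ lie in $(-N,N)$, and those of $|G(Nt)|^2$ lie in $N\mathbb Z$. ∎

For real $\lambda\ne0$ and $n\ge1$ define
$$C_{\lambda,n}(t)=n^{-1/2}\sum_{0\le k<n}e\Big(\frac{\lambda k^2}{2n}-kt\Big).$$
For $|\lambda|\le1$, let $A_\lambda\subset\mathbb T$ be the image of the closed interval with endpoints $0$ and $\lambda$. The following lemma is proved in Appendix A.

**Lemma 11.**

1. *If $0<|\lambda|\le1$, then $|C_{\lambda,n}|\to|\lambda|^{-1/2}\mathbf 1_{A_\lambda}$ in $L^2(m)$ as $n\to\infty$.*
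2. *For every $\varepsilon>0$ there is $\lambda_0$ with the following property. If $\lambda$ is rational and $|\lambda|\ge\lambda_0$, then $\||C_{\lambda,n}|-1\|_2\le\varepsilon$ for all sufficiently large integers $n$ with $(n-1)/\lambda\in2\mathbb Z$.*

### 4.2 Nonparallel frequencies can share the circle

Let $S\subset\mathbb Z^r$ be a finite nonempty set of nonzero, pairwise nonparallel vectors. Put $S^\pm=S\cup(-S)$, and fix weights $w_\xi=w_{-\xi}>0$ for $\xi\in S^\pm$. We first allot a part of the circle to each $\xi$.

**Lemma 12.** *Let $\sum_{S^\pm}w_\xi=1$ and $\eta>0$. There are disjoint open sets $E_\xi\subset\mathbb T\setminus\{0\}$, $\xi\in S^\pm$, with $E_{-\xi}=-E_\xi$, and a probability measure $\nu$ on $\mathbb T^r$, with the following property. For each $\xi\in S$, the distribution of $\xi\cdot\theta$ under $\nu$ has density at most $(1+\eta)w_\xi^{-1}\mathbf 1_{E_\xi}$.*

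*Proof.* Cut $(0,1/2)$ into $P$ equal open cells. Label them independently, using the label $\xi\in S^\pm$ with probability $w_\xi$. Give each reflected cell the opposite label, and let $E_\xi$ be the union of the cells labelled $\xi$. Put
$$\chi_\xi=w_\xi^{-1}\mathbf 1_{E_\xi},\qquad Z(\theta)=\prod_{\xi\in S}\chi_\xi(\xi\cdot\theta).$$
Let $Z_\xi$ be the same product with the factor $\xi$ omitted. Let $G_\xi$ be the kernel of $\theta\mapsto\xi\cdot\theta$, with its Haar probability measure, and set
$$\rho_\xi(\theta)=\int_{G_\xi}Z_\xi(\theta+u)\,du .$$
All these functions are bounded by a constant independent of $P$. With $\mathbb E$ denoting expectation over the labels, we claim that
$$\mathbb E\int Z\,d\theta\to1,\qquad\mathbb E\int(\rho_\xi-1)^2\,d\theta\to0\qquad(P\to\infty).\tag{3}$$

The second expression is the integral of
$$\mathbb E\big[(Z_\xi(\theta+u)-1)(Z_\xi(\theta+u')-1)\big]$$
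over $(\theta,u,u')\in\mathbb T^r\times G_\xi^2$. For almost every such triple, the points $\zeta\cdot(\theta+u)$ and $\zeta\cdot(\theta+u')$, $\zeta\in S\setminus\{\xi\}$, are irrational and distinct even up to sign. Indeed, each sum or difference of two of them either is uniformly distributed in $\theta$, or equals $\pm\zeta\cdot(u-u')$. The latter is uniformly distributed because $\zeta$ is not parallel to $\xi$.

For such a triple and all large $P$, these points lie in cells with independent labels. The corresponding factors are then independent with mean one, so the integrand is zero. Dominated convergence gives the second limit in (3). The first follows in the same way from the points $\xi\cdot\theta$, $\xi\in S$.

Put $\kappa=\sqrt{1+\eta}$. Let $Z'$ equal $Z$ where $\rho_\xi\le\kappa$ for all $\xi\in S$, and zero elsewhere. By (3), $\mathbb E\int Z'\to1$. Fix $P$ and a labelling with $\int Z'\ge1/\kappa$. For $\psi\ge0$, averaging over $G_\xi$ yields
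$$\int\psi(\xi\cdot\theta)Z'(\theta)\,d\theta\le\int(\psi\chi_\xi)(\xi\cdot\theta)\,\mathbf 1_{\{\rho_\xi\le\kappa\}}\,\rho_\xi\,d\theta\le\kappa\int\psi\chi_\xi\,dm .$$
So we can take $\nu$ proportional to $Z'd\theta$. ∎

**Proposition 13.** *Let $\sum_{S^\pm}w_\xi\le1$ and $\varepsilon>0$. There are arbitrarily large $q$ and points $y_0,\dots,y_{q-1}\in\mathbb T^r$ such that*
$$\sum_{\xi\in S^\pm}\sqrt{w_\xi}\,|Y_\xi|\le_\varepsilon1,\qquad\text{where}\quad Y_\xi(t)=q^{-1/2}\sum_{k<q}e(\xi\cdot y_k-kt).$$

*Proof.* Enlarging the weights, we may assume that they sum to one. Choose $\eta>0$ with $(1+\eta)^{3/2}\le1+\varepsilon/2$, and apply Lemma 12. The sequence will consist of $H$ blocks. The contributions of the blocks to $Y_\xi$ will be concentrated on disjoint subsets of $E_\xi$.

**1. Overlapping intervals.** Choose $v_0\in\mathbb R^r$ such that $\lambda_\xi:=\xi\cdot v_0$ satisfies $0<|\lambda_\xi|<1$ for all $\xi\in S$. The sets $E_\xi$ are open. So if $v_0$ is small enough, the event
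$$\xi\cdot\theta+A_{\lambda_\xi}\subset E_\xi\quad\text{for all }\xi\in S$$
has $\nu$-probability at least $(1+\eta)^{-1}$. Condition $\nu$ on this event. Then each $\xi\cdot\theta$ has density at most $(1+\eta)^2/w_\xi$.

Draw $\theta_0,\dots,\theta_{H-1}$ independently from the conditioned measure, and put
$$J_{\xi,h}=\xi\cdot\theta_h+A_{\lambda_\xi}\subset E_\xi,\qquad R_\xi=\max_t\#\{h:t\in J_{\xi,h}\}.$$
By the Glivenko–Cantelli theorem, the empirical distributions of the points $\xi\cdot\theta_h$ converge uniformly on arcs. We can therefore fix $H$ and a sample with
$$R_\xi\le(1+\eta)^3H|\lambda_\xi|/w_\xi\qquad(\xi\in S).\tag{4}$$

**2. Disjoint rectangles.** For fixed $\xi$, the $J_{\xi,h}$ are intervals in $(0,1)$ covering no point more than $R_\xi$ times. Colour them greedily in the order of their left endpoints. This gives colours $c_\xi(h)\in\{0,\dots,R_\xi-1\}$ such that intersecting intervals have different colours. Put
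$$J'_{\xi,h}=\big[c_\xi(h)/R_\xi,\ (c_\xi(h)+1)/R_\xi\big).$$
For fixed $\xi$, the rectangles $J_{\xi,h}\times J'_{\xi,h}$ are pairwise disjoint.

**3. The sequence.** Write $S=\{\xi_1,\dots,\xi_s\}$. Let $\eta_1>0$; it will be chosen last. For $1\le i\le s$, the integer lattice in $\xi_i^\perp$ contains a vector orthogonal to no other element of $S$. Add a large multiple of this vector to $\xi_i/(R_{\xi_i}|\xi_i|^2)$. The result $v_i\in\mathbb Q^r$ satisfies $\xi_i\cdot v_i=1/R_{\xi_i}$, while $|\xi_j\cdot v_i|$ is as large as we wish for $j\ne i$.

For finitely many nonzero rational $\lambda$, the conditions $(n-1)/\lambda\in2\mathbb Z$ have arbitrarily large common integer solutions. So Lemma 11 provides such vectors $v_i$ and integers $n_0,\dots,n_s$ for which the following hold with $L^2$ error at most $\eta_1$, for all $\xi\in S$:
$$|C_{\xi\cdot v_i,n_i}|\approx\begin{cases}|\lambda_\xi|^{-1/2}\mathbf 1_{A_{\lambda_\xi}},&i=0,\\ R_\xi^{1/2}\mathbf 1_{[0,1/R_\xi)},&i\ge1,\ \xi=\xi_i,\\ 1,&i\ge1,\ \xi\ne\xi_i.\end{cases}\tag{5}$$
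Here $n_0$ can be arbitrarily large.

Put $\theta_{0,h}=\theta_h$. For $i\ge1$ choose $\theta_{i,h}\in\mathbb T^r$ with $\xi_i\cdot\theta_{i,h}=c_{\xi_i}(h)/R_{\xi_i}$. Let $N_0=1$, $N_{i+1}=n_iN_i$ and $q=HN_{s+1}$. Each $0\le k<q$ has a unique expansion $k=hN_{s+1}+\sum_{i=0}^sk_iN_i$ with $0\le h<H$ and $0\le k_i<n_i$. Define
$$y_k=\sum_{i=0}^s\Big(\frac{k_i^2}{2n_i}v_i+k_i\theta_{i,h}\Big)\bmod\mathbb Z^r .$$
Then
$$Y_\xi(t)=H^{-1/2}\sum_{h<H}e(-hN_{s+1}t)\prod_{i=0}^sC_{\xi\cdot v_i,n_i}(N_it-\xi\cdot\theta_{i,h}).\tag{6}$$

**4. The estimate.** Fix $\xi=\xi_j$ and $h$. Let $u_i(t)$ be the modulus of the $i$-th factor of the product in (6). Let $b_i(t)$ be its approximant from (5), evaluated at the same argument. All $b_i$ are bounded by a constant $B\ge1$ that is independent of $\eta_1$. We have
$$\prod_iu_i-\prod_ib_i=\sum_{i=0}^su_0\cdots u_{i-1}(u_i-b_i)b_{i+1}\cdots b_s .$$
The product $u_0\cdots u_{i-1}$ is the modulus of a polynomial of norm one with $N_i$ consecutive frequencies. The difference $u_i-b_i$ is a function of $N_it$. By Lemma 10, each summand has norm at most $B^s\eta_1$.

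Put $\varepsilon'=\sqrt H(s+1)B^s\eta_1$. Summing over $h$ gives
$$|Y_\xi(t)|\le_{\varepsilon'}\Big(\frac{R_\xi}{H|\lambda_\xi|}\Big)^{1/2}\sum_{h<H}\mathbf 1_{J_{\xi,h}}(t)\,\mathbf 1_{J'_{\xi,h}}(N_jt).$$
By step 2 the last sum is at most $\mathbf 1_{E_\xi}(t)$. With (4) we obtain
$$\sqrt{w_\xi}\,|Y_\xi|\le_{\varepsilon'}(1+\eta)^{3/2}\mathbf 1_{E_\xi}.$$
The same holds for $-\xi$, since $|Y_{-\xi}(t)|=|Y_\xi(-t)|$. The sets $E_\xi$ are disjoint, so summing over $S^\pm$ proves the claim once $2s\varepsilon'\le\varepsilon/2$. ∎

### 4.3 From tori to signs

For $x\in\{\pm1\}^D$ and $I\subset\{1,\dots,D\}$, let $W_I(x)=\prod_{i\in I}x_i$ be the Walsh function.

**Lemma 14.** *Let $\alpha_I>0$, $I\ne\emptyset$, satisfy $\sum\alpha_I^2\le1$, and let $\varepsilon>0$. There are arbitrarily large $q$ and $x^{(0)},\dots,x^{(q-1)}\in\{\pm1\}^D$ such that*
$$\sum_{I\neq\emptyset}\alpha_I|X_I|\le_\varepsilon1,\qquad\text{where}\quad X_I(t)=q^{-1/2}\sum_{k<q}W_I(x^{(k)})e(-kt).$$

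*Proof.* Let $\omega=1$ on $[0,1/2)$ and $\omega=-1$ on $[1/2,1)$. Its Fourier coefficients vanish at even $j$, and have squared modulus $4/(\pi j)^2$ at odd $j$. For $y\in\mathbb T^{D\times K}$ define $x(y)_i=\prod_{l\le K}\omega(y_{il})$.

The Fourier series $\sum_\xi c_\xi e(\xi\cdot y)$ of $W_I(x(y))$ runs over the integer matrices $\xi$ whose rows in $I$ have only odd entries and whose other rows vanish. These sets of frequencies are disjoint for different $I$. On each of them $\sum|c_\xi|^2=1$, and $|c_{-\xi}|=|c_\xi|$. For $I\neq\emptyset$, the matrices with no entry $\pm1$ contribute at most $(1-8/\pi^2)^K$ to this sum.

Given $\eta>0$, we can thus choose $K$ and finite symmetric sets $S_I$ of frequencies, each having an entry $\pm1$, such that
$$W_I(x(y))=\sum_{\xi\in S_I}c_\xi e(\xi\cdot y)+\tau_I(y),\qquad\int|\tau_I|^2dy\le\eta^2 .$$
Two parallel integer vectors that each have an entry $\pm1$ agree up to sign. So Proposition 13 applies to $S^\pm=\bigcup_IS_I$, with weights $w_\xi=\alpha_I^2|c_\xi|^2$ for $\xi\in S_I$ and error $\varepsilon/2$. Let $(y_k)$ be the resulting sequence.

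Averaging over translations, we find $y_*$ with
$$\sum_Iq^{-1}\sum_{k<q}|\tau_I(y_k+y_*)|^2\le2^D\eta^2 .$$
Put $x^{(k)}=x(y_k+y_*)$. Then
$$X_I=\sum_{\xi\in S_I}c_\xi e(\xi\cdot y_*)Y_\xi+X_I',$$
where $\sum_I\|X_I'\|_2^2\le2^D\eta^2$ by Parseval's identity. The Cauchy–Schwarz inequality gives
$$\sum_I\alpha_I|X_I|\le\sum_{\xi\in S^\pm}\sqrt{w_\xi}\,|Y_\xi|+\Big(\sum_I|X'_I|^2\Big)^{1/2}.$$
It remains to take $2^{D/2}\eta\le\varepsilon/2$. ∎

### 4.4 Waiting times give flat spacers

We now turn sign vectors into integers $a$. We use the waiting time for a rare event, because the Walsh coefficients of $z^a$ then have a nearly sharp bound that does not depend on $z$.

Write $\Delta_q(t)=q^{-1/2}\sum_{k<q}e(-kt)$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$.

**Proposition 15.** *For each $\varepsilon\in(0,1/2)$ there is an integer $L\ge1$ with the following property. For arbitrarily large $q$ there are $a_0,\dots,a_{q-1}\in\{0,\dots,L\}$ and a function $g\ge0$ with $\|g\|_2\le\varepsilon$ such that, for every integer $H\ge\max\{L+1,1/\varepsilon\}$, the polynomial*
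$$P(t)=q^{-1/2}\sum_{k<q}e\big(-(kH+a_k)t\big)$$
*satisfies*
$$|P(t)|\le1+g(Ht)\qquad\text{for }\|t\|>\varepsilon,\tag{7}$$
$$\big\||P|-1\big\|_2^2\le6\sqrt\varepsilon.\tag{8}$$

It is essential below that $L$ does not depend on $q$.

*Proof.* **1. The waiting time.** Let $\delta=2^{-b}$ for an integer $b\ge1$, and let $p=1-\delta$. Split $D=bL$ signs into $L$ groups of size $b$, and give $\{\pm1\}^D$ the uniform measure.

Let $\Pi_n(x)$ be the indicator that none of the first $n$ groups consists entirely of $+1$. Thus $\Pi_0=1$, and $\Pi_n$ has mean $p^n$. Put $a=\Pi_1+\dots+\Pi_L$. For $|z|=1$,
$$z^{a}=1+(z-1)\sum_{l=1}^Lz^{l-1}\Pi_l=:\gamma(z)+\sum_{I\neq\emptyset}\gamma_I(z)W_I,$$
where the right side is the Walsh expansion.

**2. Its Walsh coefficients.** Let $n=n(I)$ be the last group that $I$ meets. The Walsh coefficient $\widehat{\Pi_l}(I)$ vanishes for $l<n$, and equals $p^{l-n}\widehat{\Pi_n}(I)$ for $l\ge n$. Hence
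$$\gamma_I(z)=z^{n-1}(z-1)\frac{1-(pz)^{L-n+1}}{1-pz}\,\widehat{\Pi_n}(I).$$
Since $|1-pz|^2=\delta^2+p|1-z|^2$, it follows that
$$|\gamma_I(z)|\le\alpha_I:=p^{-1/2}(1+p^{L-n+1})\,|\widehat{\Pi_n}(I)|\qquad\text{for all }|z|=1 .$$

The part of the Walsh expansion of $\Pi_n$ with $n(I)=n$ is $\Pi_n-p\Pi_{n-1}$, whose squared norm is $\delta p^n$. Therefore
$$\sum_I\alpha_I^2=\delta\sum_{n=1}^Lp^{n-1}(1+p^{L-n+1})^2\le(1-p^L)+2\delta Lp^L+p^{L+1}\le\beta^2,$$
where $\beta:=(1+2\delta Lp^L)^{1/2}$. The constant term satisfies
$$|\gamma(z)|=\Big|\delta\,\frac{1-(pz)^L}{1-pz}+(pz)^L\Big|\le\frac{2\delta}{\sqrt p\,|1-z|}+p^L .$$
Also $|\gamma|\le1$, since $\gamma(z)$ is the mean of $z^a$.

Choose first $b$ and then $L$ so large that $\beta\le1+\varepsilon/4$ and $|\gamma(e(-t))|\le\varepsilon/2$ for $\|t\|>\varepsilon$.

**3. The polynomial.** Apply Lemma 14 to the numbers $\alpha_I/\beta$ with error $\varepsilon/8$. Then $g_0:=(\sum_I\alpha_I|X_I|-1)_+$ satisfies
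$$\|g_0\|_2\le\beta-1+\beta\varepsilon/8\le\varepsilon/2 .$$
With $a_k=a(x^{(k)})$ and $z=e(-t)$ we have
$$P(t)=\gamma(z)\Delta_q(Ht)+\sum_{I\ne\emptyset}\gamma_I(z)X_I(Ht).$$
Put $g=g_0+\frac\varepsilon2|\Delta_q|$, so that $\|g\|_2\le\varepsilon$. Then $|P|\le1+G$ everywhere, where
$$G(t)=g(Ht)+\mathbf 1_{\{\|t\|\le\varepsilon\}}|\Delta_q(Ht)| .$$
This proves (7).

The function $|\Delta_q(Ht)|^2$ has integral $1/H$ over every interval of length $1/H$. Hence
$$\|G\|_2\le\varepsilon+(2\varepsilon+1/H)^{1/2}\le3\sqrt\varepsilon .$$
As $H>L$, the frequencies of $P$ are distinct. So $1=\int|P|^2\le\int|P|+\|G\|_2$, and
$$\||P|-1\|_2^2=2-2\int|P|\le6\sqrt\varepsilon .\qquad∎$$

## 5 A rank one system with simple Lebesgue spectrum

An mpt has *rank one* if it has a sequence of Rokhlin towers $B_n,TB_n,\dots,T^{h_n-1}B_n$ such that every measurable set is approximated in measure by unions of levels of the $n$-th tower as $n\to\infty$. Such systems have simple spectrum; see [KK24, section 3.5].

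**Theorem 16.** *There is a rank one transformation of a nonatomic standard probability space with simple Lebesgue spectrum.*

*Proof.* **1. Cutting and stacking.** Let $\varepsilon_n=16^{-n}$ for $n\ge1$, and let $L_n$ be given by Proposition 15. Start with a tower of intervals of height $h_1\ge L_1/\varepsilon_1$.

Given tower $n$, of height $h_n\ge L_n/\varepsilon_n$, put $H_n=h_n+L_n$. Apply Proposition 15 with $\varepsilon_n$, taking $q_n\ge2$ so large that
$$h_{n+1}:=q_nH_n\ge L_{n+1}/\varepsilon_{n+1}.$$
Denote the resulting data by $a_{n,k}$ and $g_n$. Let $P_n$ be the polynomial for $H=H_n$.

Cut tower $n$ into $q_n$ columns of equal width. Add $a_{n,k}$ new levels below column $k$ and $L_n-a_{n,k}$ above it. Stack the columns in order to form tower $n+1$.

This multiplies the total measure by $1+L_n/h_n\le1+\varepsilon_n$. So the union of the towers has finite measure, which we normalize to one. Moving each level up by one defines an invertible mpt $T$ almost everywhere. It has rank one, because the levels are intervals whose lengths tend to zero.

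**2. The Riesz product.** This step is standard [Bou93, CN94]. Let $B_n$ be the base of tower $n$, and let $f_n=\mu(B_n)^{-1/2}\mathbf 1_{B_n}$. By construction,
$$f_n=q_n^{-1/2}\sum_{k<q_n}\mathcal U^{-(kH_n+a_{n,k})}f_{n+1}.\tag{9}$$

Fix $n$, and put $Q_N=P_n\cdots P_{N-1}$ for $N>n$. The set $B_n$ is a union of $q_n\cdots q_{N-1}$ levels of tower $N$. The polynomial $Q_N$ is the normalized sum of $e(-it)$ over their heights $i\in[0,h_N)$. In particular $\|Q_N\|_2=1$.

For $j\ge0$, the map $T^j$ sends level $i$ to level $i+j$, except on the top $j$ levels. Counting pairs of levels gives
$$\Big|\langle\mathcal U^jf_n,f_n\rangle-\int e(jt)|Q_N(t)|^2dt\Big|\le\frac{j}{q_n\cdots q_{N-1}} .$$
Hence $|Q_N|^2m\to\sigma_{f_n}$ weakly.

**3. The limit density is positive.** By (8), $\sum_N\||P_N|-1\|_2<\infty$. Thus $\sum_N\big||P_N(t)|-1\big|<\infty$ almost everywhere. Each $P_N$ has finitely many zeros. So $|Q_N|$ converges almost everywhere to a function $\Phi_n$ with $0<\Phi_n<\infty$.

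**4. There is no singular part away from zero.** Fix $K>n$. For $\|t\|>\varepsilon_K$ and $N\ge K$, inequality (7) gives
$$|Q_{N+1}(t)|\le|Q_N(t)|+|Q_N(t)|\,g_N(H_Nt).$$
On this set, therefore,
$$\sup_{N\ge K}|Q_N(t)|\le|Q_K(t)|+\sum_{N\ge K}|Q_N(t)|\,g_N(H_Nt).$$
Since $h_N\le H_N$, Lemma 10 shows that the $N$-th summand has norm $\|g_N\|_2\le\varepsilon_N$. So the right side lies in $L^2(m)$.

By dominated convergence, $\int\psi\,d\sigma_{f_n}=\int\psi\Phi_n^2\,dm$ for every continuous $\psi$ supported in $\{\|t\|>\varepsilon_K\}$. Letting $K\to\infty$, we obtain
$$\sigma_{f_n}=\Phi_n^2\,m+c_n\delta_0\qquad\text{for some }c_n\ge0 .\tag{10}$$

**5. Conclusion.** By (9), $f_n$ corresponds to $P_n$ under the identification $\mathcal Z_{f_{n+1}}\cong L^2(\sigma_{f_{n+1}})$. As $P_n(0)=\sqrt{q_n}$, formula (10) shows that $P_n\neq0$ almost everywhere for $\sigma_{f_{n+1}}$. Hence $\mathcal Z_{f_n}=\mathcal Z_{f_{n+1}}$ for all $n$.

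It follows that $\mathcal Z_{f_1}$ contains the indicators of all levels of all towers, so $\mathcal Z_{f_1}=L^2_\mu$. Thus $\mathcal U$ is multiplication by $e(t)$ on $L^2(\Phi_1^2m+c_1\delta_0)$.

The fixed vectors are those supported on the atom. They form a space of dimension at most one, which must be the constants. The orthogonal complement is $L^2(\Phi_1^2m)$. Since $\Phi_1>0$ almost everywhere, multiplication by $\Phi_1$ maps it unitarily onto $L^2(m)$ and commutes with multiplication by $e(t)$. ∎

**Corollary 17.** *There is a dense set of rank one transformations in $\mathrm{MPT}$ for which a prevalent $f\in L^2_\mu$ has $\operatorname{err}(f)>0$. On the other hand, for every rank one transformation, a prevalent pair of observables is jointly predictive.*

*Proof.* The system of Theorem 16 is ergodic on a nonatomic space, hence aperiodic. Its conjugates are dense by the Conjugacy Lemma, and Proposition 5 applies to each of them. Every rank one system has $\ell(T)\le\operatorname{mult}(T)=1$, so Theorem 9 applies with $r=2$. ∎

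## 6 Discussion and outlook

For linear prediction, the topological and the measure-theoretic notions of a typical observable can give opposite answers. By Theorem 7, this happens exactly for simple spectrum with a Lebesgue component. By Theorem 16, that case occurs among rank one systems. Corollary 17 also shows that the generic set of mpts in Theorem 8 cannot be replaced by an open dense one.

The results concern the limit of infinite delay in $L^2_\mu$. They give no rate in the delay depth, and they do not address the almost sure convergence of the filter raised in [KK24]. We have not bounded the cutting numbers $q_n$, and we do not know whether the system of Theorem 16 has a smooth model.

## References

[AP00] S. Alpern and V. S. Prasad. *Typical dynamics of volume preserving homeomorphisms.* Cambridge University Press, 2000.

[Bou93] J. Bourgain. On the spectral type of Ornstein's class one transformations. *Israel J. Math.* 84:53–63, 1993.

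[Bra55] J. Bram. Subnormal operators. *Duke Math. J.* 22:75–94, 1955.

[CN94] J. R. Choksi and M. G. Nadkarni. The maximal spectral type of a rank one transformation. *Canad. Math. Bull.* 37:29–36, 1994.

[Dur70] P. L. Duren. *Theory of $H^p$ spaces.* Academic Press, 1970.

[eA22] e. H. el Abdalaoui. $L^1$-flat polynomials and simple Lebesgue spectrum for conservative maps exist: A simple proof. arXiv:2210.15480.

[Gue99] M. Guenais. Morse cocycles and simple Lebesgue spectrum. *Ergodic Theory Dynam. Systems* 19:437–446, 1999.

[Hal17] P. R. Halmos. *Lectures on ergodic theory.* Dover, 2017.

[HL14] G. H. Hardy and J. E. Littlewood. Some problems of Diophantine approximation II. *Acta Math.* 37:193–239, 1914.

[KK24] P. Koltai and P. Kunde. A Koopman–Takens theorem: Linear least squares prediction of nonlinear time series. *Commun. Math. Phys.* 405, 2024. arXiv:2308.02175.

[KR97] I. Klemes and K. Reinhold. Rank one transformations with singular spectral type. *Israel J. Math.* 98:1–14, 1997.

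[KS67] A. Katok and A. Stepin. Approximations in ergodic theory. *Uspehi Mat. Nauk* 22:81–106, 1967.

[Nad20] M. Nadkarni. *Spectral theory of dynamical systems.* Springer, 2nd edition, 2020.

[OAI26a] OpenAI. A smooth three-torus diffeomorphism with simple Lebesgue spectrum. Preprint, github.com/openai/math, September 2026.

[OAI26b] OpenAI. Asymptotically minimal maxima of real Littlewood polynomials. Preprint, github.com/openai/math, September 2026.

[OAI26c] OpenAI. Ultraflat real Littlewood polynomials. Preprint, github.com/openai/math, October 2026.

[Pri10] A. A. Prikhod'ko. On flat trigonometric sums and ergodic flow with simple Lebesgue spectrum. arXiv:1002.2808.

[Sim10] B. Simon. *Szegő's theorem and its descendants.* Princeton University Press, 2010.

[SYC91] T. Sauer, J. A. Yorke, and M. Casdagli. Embedology. *J. Stat. Phys.* 65:579–616, 1991.

[Tak81] F. Takens. Detecting strange attractors in turbulence. *Lecture Notes in Math.* 898:366–381, 1981.

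[WM57] N. Wiener and P. Masani. The prediction theory of multivariate stochastic processes I. *Acta Math.* 98:111–150, 1957.

## Appendix A. Proof of Lemma 11

We first prove an $L^2$ form of the classical transformation formula for quadratic exponential sums [HL14]. For part 2 we then choose $n$ so that the sum over stationary points is itself flat. A similar device appears in [Pri10].

Fix $\lambda\ne0$, and put $\kappa=e(\operatorname{sgn}(\lambda)/8)$. For bounded $\varphi$ supported in $[0,1]$ define
$$C^\varphi(t)=n^{-1/2}\sum_{k\in\mathbb Z}\varphi(k/n)\,e\Big(\frac{\lambda k^2}{2n}-kt\Big),$$
$$D^\varphi(t)=\kappa|\lambda|^{-1/2}\sum_{j\in\mathbb Z}\varphi\Big(\frac{t+j}\lambda\Big)e\Big(-\frac{n(t+j)^2}{2\lambda}\Big).$$

Let first $\varphi\in C_c^\infty(0,1)$. Poisson summation gives $C^\varphi(t)=\sum_jG(t+j)$, where
$$G(x)=\sqrt n\int\varphi(s)\,e(n\lambda s^2/2-nsx)\,ds=\kappa|\lambda|^{-1/2}e\Big(-\frac{nx^2}{2\lambda}\Big)\varphi_n(x/\lambda)$$
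and $\widehat{\varphi_n}(u)=e(-u^2/(2n\lambda))\,\widehat\varphi(u)$. The second equality follows by completing the square and using the Fourier transform of $e(n\lambda s^2/2)$.

As $n\to\infty$ through real values, $\varphi_n\to\varphi$ in the Schwartz space. In particular $\sup_x(1+x^2)|\varphi_n(x)-\varphi(x)|\to0$. So $C^\varphi-D^\varphi\to0$ uniformly.

Now let $\chi=\mathbf 1_{[0,1)}$, so that $C^\chi=C_{\lambda,n}$. Parseval's identity and Riemann sums give
$$\|C^\chi-C^\varphi\|_2\to\|\chi-\varphi\|_{L^2(\mathbb R)} .$$
The sum defining $D^{\chi-\varphi}(t)$ has at most $|\lambda|+1$ nonzero terms. By the Cauchy–Schwarz inequality,
$$\|D^\chi-D^\varphi\|_2^2\le(|\lambda|+1)\|\chi-\varphi\|^2_{L^2(\mathbb R)} .$$
Approximating $\chi$ by smooth $\varphi$, we conclude that
$$\|C_{\lambda,n}-D^\chi\|_2\to0\qquad(n\to\infty).\tag{11}$$

**Part 1.** If $|\lambda|\le1$, the sum $D^\chi(t)$ has at most one nonzero term. Hence $|D^\chi|=|\lambda|^{-1/2}\mathbf 1_{A_\lambda}$ almost everywhere, and (11) gives the claim.

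**Part 2.** Since $C_{-\lambda,n}(t)=\overline{C_{\lambda,n}(-t)}$, we may assume $\lambda\ge1$. For $t\in[0,1)$, the sum $D^\chi(t)$ runs over $0\le j<\lambda-t$. Extending it to $0\le j<\lambda$ adds at most one term.

If $(n-1)/\lambda\in2\mathbb Z$, then
$$e\Big(-\frac{n(t+j)^2}{2\lambda}\Big)=e\Big(-\frac{nt^2}{2\lambda}\Big)\,e\Big(-\frac{j^2}{2\lambda}-j\,\frac{nt}\lambda\Big).$$
Consequently
$$\Big||D^\chi(t)|-|C_{-1,\lambda}(nt/\lambda)|\Big|\le\lambda^{-1/2}.$$
The function $C_{-1,\lambda}$ has period one, and $n/\lambda\to\infty$. Together with (11), this gives along the admissible $n$
$$\limsup_{n\to\infty}\big\||C_{\lambda,n}|-1\big\|_2\le\lambda^{-1/2}+\big\||C_{-1,\lambda}|-1\big\|_2 .$$
By part 1, applied with parameter $-1$ and real length $\lambda$, the right side tends to zero as $\lambda\to\infty$. ∎
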